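# A polynomial Kazhdan–Margulis theorem for hyperbolic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every hyperbolic $n$-manifold of finite volume contains an embedded ball of radius $c/(n^3\log n)$, where $c>0$ is absolute. For closed manifolds, the previously known radii were exponentially small in $n$. The lower bound for the volume of a closed odd-dimensional hyperbolic manifold improves from $e^{-O(n^2)}$ to $n^{-(7/2+o(1))n}$. We also obtain polynomial bounds for the thin part and the diameter, and a better asymptotic volume bound for orbifolds.

## 1. Introduction

### The problem and previous results

By the Kazhdan–Margulis theorem [KM], every complete hyperbolic $n$-manifold contains an embedded ball whose radius depends only on $n$. We study how this radius, and the least possible volume, behave as $n\to\infty$. To our knowledge, the best previous results are the following.

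* **Embedded balls.** Martin [Ma], with a correction by Friedland and Hersonsky [FH], obtained the radius $0.0025/17^{\lfloor n/2\rfloor}$. Kellerhals [Ke] gave a quantitative thick–thin decomposition, whose constant is also exponentially small. For *noncompact* manifolds of finite volume, Gendulphe [Ge] obtained a positive radius independent of $n$.
* **Volumes of manifolds.** For even $n$, Gauss–Bonnet gives $\operatorname{vol}M\ge\frac12\operatorname{vol}S^n$. For closed manifolds of odd dimension, embedded balls give only $e^{-O(n^2)}$. See [Be, §5] and [BB, §6] for discussion.
* **Volumes of orbifolds.** Adeboye and Wei [AW], and then Adeboye, Wang and Wei [AWW], obtained bounds of the form $e^{-O(n^2\log n)}$.

Belolipetsky [Be, §5] calls it an important open problem to improve the exponentially small bounds for the Margulis constant, and speculates that a polynomial bound exists. Such a bound would give embedded balls of polynomial radius. Gorodski, Lange, Lytchak and Mendes [GLLM] ask whether diameters of hyperbolic manifolds have a universal lower bound.

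### New results

We settle whether the Kazhdan–Margulis radius of finite-volume hyperbolic manifolds decays exponentially: it does not. Below, $c$, $C$ and $n_0$ are positive absolute constants. Manifolds are connected and need not be orientable.

**Theorem 1.** *Every complete hyperbolic manifold $M$ of finite volume and dimension $n\ge2$ contains an embedded ball of radius $c/(n^3\log n)$. In particular,*
$$\operatorname{vol}M\ \ge\ n^{-(7/2+o(1))n}.$$

**Theorem 2.** *Let $M$ be a closed hyperbolic manifold of dimension $n\ge n_0$.*

*(a) For every $r>0$,*
$$\operatorname{vol}\{y\in M:\operatorname{inj}(y)\le r\}\le (C\,r\,n^3\log n)^{n-1}\operatorname{vol}M .$$

*(b) The diameter of $M$ is at least $c/(n^2\log n)$.*

Power-law bounds for thin parts, with constants depending on the ambient group, are known in great generality [GLM]. The new feature of (a) is its dependence on $n$.

**Theorem 3.** *Every lattice $\Gamma<O^+(n,1)$, $n\ge2$, has a conjugate all of whose nontrivial elements satisfy $\|\gamma-1\|\ge 1/10$ in operator norm. Consequently, every hyperbolic $n$-orbifold has volume at least $e^{-Cn^2}$.*

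A norm bound of this kind was known for torsion-free groups [Ma], and with a constant depending on the orders of the torsion elements [Ad].

We do not prove a polynomial bound for the Margulis constant itself, or a dimension-free diameter bound. Our constants are effective but not optimized, and the improvements concern large $n$.

### Method and credit

The starting point for Theorem 3 is the proof of Theorem A of Salehi Golsefidy [SG], which gives a Kazhdan–Margulis neighbourhood independent of the rank for Chevalley groups over $\mathbb F_q((1/t))$. He takes an extremal conjugate of the lattice, attaches a parabolic subgroup to its small elements, and pushes them away from the identity using a dilation associated with that subgroup. In §2 we transplant this argument to prove Theorem 3.

For Theorems 1 and 2, small displacement does not imply closeness to the identity, because rotational parts may be large. Removing them by pigeonholing costs a factor exponential in $n$. We keep the rotational parts, attach to each element its maximal cyclic subgroup, and dilate away from all the axes simultaneously. We then count over conjugacy classes, as on the geometric side of Selberg's trace formula.

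The dilation preserves a certain mass. The main new ingredient, Proposition 5, shows that there is too much of this mass near a thin point for all points to be thin. Its proof averages a logarithmic determinant over a cyclic group with positive definite weights. That device is borrowed from Blanksby and Montgomery [BM].

Throughout, $\omega_k$ is the volume of the Euclidean unit $k$-ball. A hyperbolic $n$-ball of radius $r$ has volume at least $\omega_nr^n$, and $\omega_n=n^{-(1/2+o(1))n}$.

## 2. Pushing at an extremal point: proof of Theorem 3

Use the hyperboloid model, with Lorentz form $\langle\cdot,\cdot\rangle$ and $\langle x,x\rangle=-1$ on $\mathbb H^n$. Each $x\in\mathbb H^n$ defines a Euclidean product
$$(a,b)_x=\langle a,b\rangle+2\langle a,x\rangle\langle b,x\rangle .$$
Let $F_\gamma(x)=\|\gamma-1\|_x$ be the corresponding operator norm. Changing $x$ amounts to conjugating $\gamma$.

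A unit-speed geodesic through $x$ has the form $e^{sH}x$, where $H$ is self-adjoint for $(\cdot,\cdot)_x$ with eigenvalues $1,0,-1$. We have
$$F_\gamma(e^{sH}x)=\|e^{-sH}(\gamma-1)e^{sH}\|_x .$$
For $\gamma\ne1$, the function $\log F_\gamma$ is therefore $2$-Lipschitz. It is convex by the three-lines theorem. Also $F_\gamma\ge r_\gamma$, where $r_\gamma$ is the spectral radius of $\gamma-1$.

**Lemma 4.** *Let $\gamma\ne1$.*

*(i) If $\gamma$ fixes $o\in\mathbb H^n\cup\partial\mathbb H^n$, then $F_\gamma\to r_\gamma$ along every geodesic tending to $o$.*

*(ii) The closed set $\{F_\gamma=r_\gamma\}$ has empty interior.*

*Proof.* (i) If $o\in\mathbb H^n$, then $\gamma$ is orthogonal for $(\cdot,\cdot)_o$, so $\gamma-1$ is normal. If $o=\lim_{s\to\infty}e^{sH}x$, then $\gamma$ is block triangular for the eigenspaces of $H$. The matrices $e^{-sH}\gamma e^{sH}$ converge to its block diagonal part $\operatorname{diag}(\lambda,m,\lambda^{-1})$, with $m$ orthogonal. This limit is normal and has the same eigenvalues as $\gamma$.

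(ii) Choose a complex eigenvector $b$ with $\gamma b=\zeta b$ and $|\zeta-1|=r_\gamma$. Suppose $F_\gamma(x)=r_\gamma$. An eigenvector whose eigenvalue has modulus equal to the operator norm is also an eigenvector of the adjoint. Thus $(\gamma a,b)_x=\zeta(a,b)_x$ for all $a$, using the Hermitian extension. Equivalently,
$$(\gamma^{-1}-\zeta)\big(\bar b+2\langle\bar b,x\rangle x\big)=0 .$$
If this holds on an open set, it holds on all of $\mathbb H^n$ by analyticity. Letting $x$ tend to infinity gives $\langle\bar b,\xi\rangle(\gamma^{-1}-\zeta)\xi=0$ for every null vector $\xi$. The null vectors with $\langle\bar b,\xi\rangle\neq0$ span the space. Hence $\gamma$ is scalar, so $\gamma=1$, a contradiction. ∎

Let $\Gamma$ be a lattice and put $\eta=\min_{\gamma\ne1}F_\gamma$. This function is positive, continuous and $\Gamma$-invariant.

The elements with $d(x,\gamma x)\le2$ satisfy $\|\gamma^{\pm1}\|_x\le e^2$ and are $e^{-2}\eta(x)$-separated. Packing in the normed space of matrices bounds their number by $(1+2e^4/\eta(x))^{(n+1)^2}$. Therefore
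$$\operatorname{vol}\big(\text{image of }B(x,1)\text{ in }\Gamma\backslash\mathbb H^n\big)\ge\omega_n\big(1+2e^4/\eta(x)\big)^{-(n+1)^2}.\tag{1}$$
The total volume is finite, so each set $\{\eta\ge\eta_0\}$ with $\eta_0>0$ is compact modulo $\Gamma$. Thus $\eta$ attains its maximum at some point $x$.

Suppose $\eta(x)<1/10$, and let $S$ be the finite set of $\gamma\neq 1$ with $F_\gamma(x)\le1/10$. For $a,b$ within $1/10$ of the identity,
$$\|[a,b]-1\|\le \frac{2\|a-1\|\,\|b-1\|}{0.9^2}\le\tfrac14\|b-1\| .$$
By discreteness, all sufficiently long iterated commutators of elements of $S$ are trivial. This is Zassenhaus's argument, and it shows that $\langle S\rangle$ is nilpotent, hence elementary. An isometry interchanging two ideal points has eigenvalue $-1$, so it is not in $S$. Consequently $S$ has a common fixed point $o\in\mathbb H^n\cup\partial\mathbb H^n$.

Move $x$ slightly away from $o$, in any direction if $o=x$. By convexity and Lemma 4(i), this strictly increases $F_\gamma$ for every $\gamma\in S$ with $F_\gamma(x)>r_\gamma$. By Lemma 4(ii), a further arbitrarily small perturbation makes $F_\gamma>r_\gamma$ for the remaining $\gamma\in S$. The Lipschitz bound keeps $F_\gamma$ uniformly above $\eta(x)$ for nontrivial $\gamma\notin S$. We have increased $\eta$, a contradiction.

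Thus $\eta(x)\ge1/10$, and (1) gives the volume bound. ∎

## 3. The scaling formula and the tube inequality

Put $N=n-1$. Around a geodesic, use coordinates $(s,v)\in\mathbb R\times\mathbb R^N$ for the point
$$\big(\sqrt{1+|v|^2}\cosh s,\ \sqrt{1+|v|^2}\sinh s,\ v\big).$$
The metric is $(1+|v|^2)ds^2+|dv|^2-(v\cdot dv)^2/(1+|v|^2)$. The volume element is therefore $ds\,dv$, and
$$\begin{aligned}
d((s,v),(s,v'))&\le|v-v'|,\\
d((s,v),(0,v))&\le|s|(1+|v|),\\
d((0,v),(0,\mu v))&\le|\log\mu|\qquad(\mu>0).
\end{aligned}\tag{2}$$

Midpoints in the hyperboloid satisfy
$$z+z'=2\cosh\!\big(d(z,z')/2\big)\operatorname{mid}(z,z').\tag{3}$$
By convexity of distance, moving each of $z,z'$ by at most $r$ moves their midpoint by at most $r$.

Let $\gamma$ be loxodromic, with translation length $\ell(\gamma)$ and rotational part $m\in O(N)$. In coordinates around its axis,
$$Q_\gamma(z):=2\cosh d(z,\gamma z)-2\cosh\ell(\gamma)=\lambda_\gamma^2|v|^2+|v-mv|^2,\tag{4}$$
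where $\lambda_\gamma=2\sinh(\ell(\gamma)/2)$. Let $D(\gamma)$ be the square root of the determinant of this quadratic form in $v$.

Suppose $\gamma$ lies in a cyclic group $\Lambda$ whose generator has translation length $\ell_\Lambda$. A linear change of variables gives, for every measurable $\psi\ge0$,
$$\int_{\Lambda\backslash\mathbb H^n}\psi(Q_\gamma(z))\,dz=\frac{\ell_\Lambda}{D(\gamma)}\int_{\mathbb R^N}\psi(|v|^2)\,dv .\tag{5}$$
Dilating away from the axis changes the scale of $Q_\gamma$, and the same mass $\ell_\Lambda/D(\gamma)$ appears at every scale.

Fix
$$A=4\pi e^{16},\qquad h=\frac1{8n^2},\qquad t=\frac hA,\qquad c_1=\frac{e^{-48}}{8A}.$$
For a discrete group $G$ whose nontrivial elements are loxodromic, define the $G$-invariant function
$$w_G(z)=(\pi t^2)^{-N/2}\sum_{\gamma\in G\setminus\{1\},\ \ell(\gamma)\le1/n}e^{-Q_\gamma(z)/t^2}.$$

Call a continuous function $\varphi\ge0$ on $\mathbb H^n$ *admissible at $y$* if

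* **(A1)** $\varphi(z)\ge e^{-1}$ whenever $d(y,z)\le n^{-3/2}$;
* **(A2)** $\frac12(\varphi(z)+\varphi(z'))\ge\cosh(d(z,z')/2)^{-n^2}\,\varphi(\operatorname{mid}(z,z'))$ for all $z,z'$.

**Proposition 5 (tube inequality).** *Let $L\ge1$, $n\ge\max(L^2,LA)$ and*
$$\varepsilon=\frac{t}{10^4LA\,n\log n}.$$
*Let $\Lambda$ be generated by a loxodromic isometry. Suppose that $y\in\mathbb H^n$ and $a\in\Lambda\setminus\{1\}$ satisfy*
$$\ell(a)\le n\varepsilon,\qquad Q_a(y)\le\varepsilon^2.\tag{6}$$
*Then every $\Lambda$-invariant function $\varphi$ admissible at $y$ satisfies*
$$\int_{\Lambda\backslash\mathbb H^n}\varphi\,w_\Lambda\ \ge\ c_1\frac Ln .$$

We prove this in §5, after deducing the main theorems.

## 4. Proofs of Theorems 1 and 2

Fix $L=40/c_1$. Then $\varepsilon$ is an absolute constant times $1/(n^3\log n)$. Let $M=\Gamma\backslash\mathbb H^n$ be closed, with $n$ sufficiently large.

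### Unfolding

Every nontrivial element of $\Gamma$ is loxodromic. It lies in a unique maximal cyclic subgroup, the stabilizer of its axis, and this subgroup is its own normalizer. Let $\mathcal C$ be a set of representatives of the conjugacy classes of these subgroups.

If $\Psi\ge0$ and $\Psi(g\gamma g^{-1},gz)=\Psi(\gamma,z)$ for all $g\in\Gamma$, then unfolding gives
$$\int_M\sum_{\gamma\ne1}\Psi(\gamma,z)\,dz=\sum_{\Lambda\in\mathcal C}\int_{\Lambda\backslash\mathbb H^n}\sum_{\gamma\in\Lambda\setminus\{1\}}\Psi(\gamma,z)\,dz .\tag{7}$$
Define
$$W=\sum_{\Lambda\in\mathcal C}\ \sum_{\gamma\in\Lambda\setminus\{1\},\ \ell(\gamma)\le1/n}\frac{\ell_\Lambda}{D(\gamma)} .$$
By (5) and (7),
$$\int_M\sum_{\gamma\ne1,\ \ell(\gamma)\le1/n}\psi(Q_\gamma(z))\,dz=W\int_{\mathbb R^N}\psi(|v|^2)\,dv .\tag{8}$$
In particular, $\int_Mw_\Gamma=W$.

### Two Poincaré series

Set
$$U(y,z)=\sum_{\gamma\in\Gamma}\big(\cosh d(\gamma y,z)\big)^{-n^2},\qquad u(y)=\sum_{\gamma\in\Gamma}\big(\cosh d(\gamma y,y)\big)^{-n^2-n}.$$
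Since $n^2>n-1$, both series converge locally uniformly. They are $\Gamma$-invariant in each variable.

**Lemma 6.** *The function $\varphi_y=U(y,\cdot)/u(y)$ is admissible at $y$.*

*Proof.* The function $\cosh d(\gamma y,z)=-\langle\gamma y,z\rangle$ is linear in $z$. Thus (A2) holds term by term, by (3) and the convexity of $x\mapsto x^{-n^2}$.

For (A1), use $(\log\cosh)''\le1$ and $\tanh^2 r\le2\log\cosh r$. For $r\geq 0$ these give
$$\begin{aligned}
n^2\log\cosh(r+n^{-3/2})&\le n^2\log\cosh r+\sqrt n\tanh r+\tfrac1{2n}\\
&\le n^2\log\cosh r+\tfrac n2\tanh^2r+1\\
&\le(n^2+n)\log\cosh r+1 .
\end{aligned}$$
Apply this with $r=d(\gamma y,y)$ and sum over $\gamma$. ∎

The integral $I_0=\int_MU(y,z)\,dy$ does not depend on $z$. Unfolding it and using the Klein model gives
$$I_0=\int_{\xi\in\mathbb R^n,\ |\xi|<1}(1-|\xi|^2)^{(n^2-n-1)/2}\,d\xi\le\Big(\frac{2\pi}{n^2-n-1}\Big)^{n/2}.$$

If $\ell(\gamma)\le1/n$, then (4) gives $\cosh d(y,\gamma y)\le\exp\big(\frac1{2n^2}+\frac12Q_\gamma(y)\big)$. So (8) implies
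$$\int_Mu\ge e^{-1}\Big(\frac{2\pi}{n^2+n}\Big)^{N/2}W .$$
Combining the last two displays, for large $n$ we obtain
$$I_0W\le\frac{e^2\sqrt{2\pi}+o(1)}{n}\int_Mu\le\frac{20}n\int_Mu .\tag{9}$$

### The counting inequality

Let $T\subset M$ be the set of $y$ such that
$$\int_M\varphi_y\,w_\Gamma\ge\frac{40}{n}.$$
By Tonelli's theorem and (9),
$$\frac{40}n\int_Tu\le\int_M\int_MU(y,z)\,w_\Gamma(z)\,dz\,dy=I_0W\le\frac{20}n\int_Mu .$$
Hence
$$\int_{M\setminus T}u\ \ge\ \frac12\int_Mu\ >\ 0.\tag{10}$$

For any maximal cyclic subgroup $\Lambda$, formula (7) gives
$$\int_M\varphi_y\,w_\Gamma\ge\int_{\Lambda\backslash\mathbb H^n}\varphi_y\,w_\Lambda .\tag{11}$$
If $\operatorname{inj}(y)\le\varepsilon/4$, some $a\ne1$ has $d(y,ay)\le\varepsilon/2$, and therefore satisfies (6). Lemma 6, Proposition 5 and (11) then show that $y\in T$. Thus
$$\operatorname{inj}(y)>\varepsilon/4\qquad\text{for all }y\in M\setminus T.\tag{12}$$

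**Proof of Theorem 1.** For closed manifolds of large dimension, combine (10) and (12). The finitely many remaining dimensions are covered by the Kazhdan–Margulis theorem, after decreasing $c$. Noncompact manifolds of finite volume contain an embedded ball of absolute positive radius by [Ge]. The volume bound follows from the size of $\omega_n$. ∎

**Proof of Theorem 2(a).** For $y\notin T$, the balls $B(\gamma y,\varepsilon/4)$ are disjoint. Since $\log\cosh$ is $1$-Lipschitz,
$$u(y)\le U(y,y)\le\frac{e^{n^2\varepsilon/4}I_0}{\omega_n(\varepsilon/4)^n}\le\frac{2I_0}{\omega_n(\varepsilon/4)^n}.$$
By (9) and (10),
$$W\le\frac{80\operatorname{vol}M}{n\,\omega_n(\varepsilon/4)^n}.$$

Suppose $r\le1/(2n)$. If $\operatorname{inj}(z)\le r$, some $\gamma\ne1$ has $\ell(\gamma)\le1/n$ and $Q_\gamma(z)\le4\sinh^2r\le9r^2$. Apply (8) to the indicator function of $[0,9r^2]$, and use $\omega_N\le n\omega_n$. For large $n$,
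$$\frac{\operatorname{vol}\{\operatorname{inj}\le r\}}{\operatorname{vol}M}\le\frac{W\omega_N(3r)^N}{\operatorname{vol}M}\le\frac{320}\varepsilon\Big(\frac{12r}\varepsilon\Big)^N\le\Big(\frac{24r}\varepsilon\Big)^N .$$
For $r>1/(2n)$, the last expression exceeds $1$, so the bound is trivial. ∎

**Proof of Theorem 2(b).** Suppose $\operatorname{diam}M\le n\varepsilon/2$. Since the injectivity radius is at most the diameter, some $a\ne1$ has $\ell(a)\le n\varepsilon$. A point $y'$ on its axis satisfies (6), as $Q_a(y')=0$.

Also $\operatorname{diam}M\le n^{-3/2}$, so every $\varphi_y$ is at least $e^{-1}$ everywhere. Each $\varphi_y$ is therefore admissible at $y'$. Proposition 5 and (11) give $T=M$, contradicting (10). ∎

## 5. Proof of the tube inequality

We divide the rotation planes of $\Lambda$ into those in which $y$ is near the axis and those in which it is far. The near planes contribute a reciprocal determinant, which is bounded below on average over $\Lambda$. Radial motion compensates for the losses in the far planes. One designated plane supplies the factor $L$.

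### Step 1. Coordinates

Replace $\Lambda$ by its subgroup of index two, and $a$ by $a^2$. The integral for the subgroup is at most twice the original integral. It therefore suffices to prove the lower bound $2c_1L/n$ for the subgroup. By (4), the hypotheses become
$$\ell(a)\le2n\varepsilon,\qquad Q_a(y)\le9\varepsilon^2.\tag{13}$$

The rotational parts now lie in $SO(N)$. Write $N=2p+\delta$ with $\delta\in\{0,1\}$. We can identify $\mathbb R^N$ with $\mathbb R^\delta\times\mathbb C^p$ so that $\gamma\in\Lambda$ acts by
$$s\mapsto s+s(\gamma),\qquad v_0\mapsto v_0,\qquad v_j\mapsto e^{i\theta_j(\gamma)}v_j\quad(1\le j\le p).$$
The index $0$ is omitted when $\delta=0$. Angles are represented in $[-\pi,\pi]$.

Choose the coordinates so that $y=(0,\mathbf y)$, all $y_j$ are real and nonnegative, and $y_1\le y_2$. Put
$$I=\{2\le j\le p:\ y_j<2h\},\qquad J=\{1,\dots,p\}\setminus I .$$
Let $J_0=J\cup\{0\}$ if $\delta=1$, and $J_0=J$ otherwise. Set $h_1=Lh$, and $h_j=h$ for the other $j\in J_0$. Define $\mathbf x$ by
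$$x_j=0\quad(j\in I),\qquad x_j=\max(y_j,2h_j)\quad(j\in J_0).$$
Since $L\le\sqrt n$,
$$|\mathbf x-\mathbf y|\le4h\sqrt n.\tag{14}$$

Set
$$\kappa=\frac1{2n},\qquad\sigma=\frac{\kappa}{1+\kappa|\mathbf x|/t},$$
so that $\sigma\le\kappa$ and $\sigma|\mathbf x|\le t$. Define a set of radii
$$E=\{(1+\alpha)\mathbf x+\xi:\ |\alpha|\le\kappa,\ |\xi_j|\le h_j\}\subset\mathbb R^{J_0}.$$
Every $\rho\in E$ satisfies $x_j/4\le\rho_j\le2x_j$.

The set $E$ is the sum of a box and a segment. Writing $X=\sum_{j\in J_0\setminus\{1\}}x_j$, we get
$$|E|=\prod_{j\in J_0}(2h_j)\cdot\Big(1+\kappa\sum_{j\in J_0}\frac{x_j}{h_j}\Big)\ge 2Lh^{|J_0|}(1+\kappa X/h).$$
Either $x_1=2Lh$, or $x_1=y_1\le y_2=x_2\le X$. Hence $|\mathbf x|\le2Lh+2X$. As $n\ge LA$, this gives $1+\kappa|\mathbf x|/t\le2A(1+\kappa X/h)$. Therefore
$$\sigma|E|\ge\frac{\kappa L}{A}\,h^{|J_0|}.\tag{15}$$

Let $\mathbb G=\mathbb R\times(\mathbb R/2\pi\mathbb Z)^J$, with Lebesgue measure. The map $\gamma\mapsto[\gamma]=(s(\gamma),(\theta_j(\gamma))_{j\in J})$ embeds $\Lambda$ as a lattice in $\mathbb G$. Consider the box
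$$B=\{(s,\vartheta)\in\mathbb G:\ |s|\le\sigma,\ |\vartheta_j|\le t/x_j\},$$
noting that $t/x_j<1$. Let $\bar B$ be its image in $\mathbb G/\Lambda$, and let $V$ be the measure of $\bar B$.

For $\zeta=(s,\vartheta)\in\mathbb G$ and $\rho\in E$, let $z(\zeta,\rho)$ be the point $(s,v)$ with
$$v_0=\rho_0,\qquad v_j=\rho_je^{i\vartheta_j}\quad(j\in J),\qquad v_j=0\quad(j\in I).$$
Then $\gamma z(\zeta,\rho)=z(\zeta+[\gamma],\rho)$.

### Step 2. The average of $\varphi$

We claim that
$$\int_{\bar B}\int_E\varphi(z(\zeta,\rho))\,d\rho\,d\zeta\ge e^{-11}V|E|.\tag{16}$$

Let $\nu(\zeta)=\#\big((\zeta+\Lambda)\cap B\big)$. The left side is the integral over $B\times E$ against $d\zeta\,d\rho/\nu(\zeta)$. This measure has total mass $V|E|$. It is invariant under each of the reflections $\zeta\mapsto-\zeta$ and $\rho\mapsto2\mathbf x-\rho$.

It thus suffices to show that $\varphi$ has average at least $e^{-11}$ on the four points $z(\pm\zeta,\rho^\pm)$. Here $\zeta=(s,\vartheta)\in B$, $\rho^\pm=\mathbf x\pm(\alpha\mathbf x+\xi)$ with $\alpha,\xi$ as in the definition of $E$, and the two signs are independent.

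Write $P(s,\alpha)=(s,(1+\alpha)\mathbf x)$. By (2), each of the four points is within
$$|\xi|+2t\sqrt n\le3h\sqrt n$$
of the corresponding point $P(\pm s,\pm\alpha)$. The latter points are within $\sigma(1+2|\mathbf x|)+2\kappa\le2/n$ of $P(0,0)$. So our four points and their iterated midpoints lie in the ball of radius $3/n$ about $P(0,0)$.

Put
$$z^\pm=\operatorname{mid}\big(z(\zeta,\rho^\pm),z(-\zeta,\rho^\pm)\big),\qquad z^*=\operatorname{mid}(z^+,z^-).$$
Since $\cosh(3/n)^{-n^2}\ge e^{-5}$, two rounds of (A2) show that the four-point average is at least $e^{-10}\varphi(z^*)$.

It remains to locate $z^*$. By (3), the midpoint of $P(s,\alpha)$ and $P(-s,\alpha)$ is $(0,(1+\alpha)\mathbf x/\mu)$, where $1\le\mu\le\cosh(2/n)$. By (2), it is within $2n^{-2}$ of $P(0,\alpha)$. The same holds with $-\alpha$ in place of $\alpha$.

The points $P(0,\alpha)$, $|\alpha|\le\kappa$, lie on one geodesic perpendicular to the axis, at distance $R(\alpha)=\operatorname{arsinh}((1+\alpha)|\mathbf x|)$ from the axis. We have $|R''(\alpha)|\le(1+\alpha)^{-2}\le2$. So the midpoint of $P(0,\alpha)$ and $P(0,-\alpha)$ is within $\kappa^2\le n^{-2}$ of $P(0,0)$.

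The Lipschitz property of midpoints and (14) now give
$$d(z^*,y)\le7h\sqrt n+3n^{-2}\le n^{-3/2}.$$
Thus $\varphi(z^*)\ge e^{-1}$ by (A1), which proves (16).

### Step 3. Positive definite weights on $\Lambda$

The tent function $\phi_b(r)=\sqrt{3/(2b)}\,(1-|r|/b)_+$ satisfies
$$\int\phi_b^2=1,\qquad\Big(\int\phi_b\Big)^2\ge b,\qquad\int(\phi_b')^2=\frac3{b^2},\qquad\int\phi_b\phi_b'=0 .$$
Let $\Phi(s,\vartheta)=\phi_\sigma(s)\prod_{j\in J}\phi_{t/x_j}(\vartheta_j)$, which is supported in $B$. Define
$$g(\gamma)=\int_{\mathbb G}\Phi(\zeta)\,\Phi(\zeta+[\gamma])\,d\zeta,\qquad Z=\sum_{\gamma\in\Lambda}g(\gamma).$$
The function $g$ is finitely supported and positive definite, with $0\le g\le1=g(1)$.

The periodization of $\Phi$ is supported in $\bar B$, and its squared $L^2$ norm on $\mathbb G/\Lambda$ is $Z$. Cauchy–Schwarz gives
$$VZ\ge\Big(\int\Phi\Big)^2\ge\sigma\prod_{j\in J}\frac t{x_j}.\tag{17}$$

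We next show that
$$Z\ge4n\log n.\tag{18}$$
Bounding a translation difference by the directional derivative in $L^2$ gives
$$1-g(\gamma)=\tfrac12\|\Phi-\Phi(\cdot+[\gamma])\|_2^2\le\frac32\Big(\frac{s(\gamma)^2}{\sigma^2}+\sum_{j\in J}\frac{x_j^2\theta_j(\gamma)^2}{t^2}\Big).$$

By (4) and (13), we have $\ell(a)|\mathbf y|\le3\varepsilon$ and
$$\sum_{j\ge1} y_j^2\theta_j(a)^2\le\frac{\pi^2}4\cdot9\varepsilon^2\le23\varepsilon^2.$$
Using (14) as well,
$$\frac{\ell(a)}\sigma=\frac{\ell(a)}\kappa+\frac{\ell(a)|\mathbf x|}t\le4n^2\varepsilon+\frac{3\varepsilon+n^{-1/2}\varepsilon}{t}\le\frac{5\varepsilon}t .$$
Also $x_j=y_j$ for $j\in J\setminus\{1\}$, while $x_1^2\le y_1^2+4L^2A^2t^2$. Therefore, for every integer $k$,
$$1-g(a^k)\le72\,\frac{k^2\varepsilon^2}{t^2}+6L^2A^2\,\theta_1(a^k)^2 .$$

Put $K=\lfloor t/(20\varepsilon)\rfloor$. It follows that $g(a^k)\ge1/2$ whenever $|k|\le K$ and $|\theta_1(a^k)|\le1/(5LA)$.

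Cover the circle by at most $32LA$ arcs of length $1/(5LA)$. One arc contains $\theta_1(a^k)$ for at least $(K+1)/(32LA)$ values of $k\in\{0,\dots,K\}$. Subtracting one such value from all of them gives that many integers satisfying both conditions. Hence
$$Z\ge\frac{K+1}{64LA}\ge\frac t{1280LA\varepsilon}\ge4n\log n,$$
which proves (18).

### Step 4. Averaging the determinant

Put $\tau=2/n$ and
$$f(\gamma)=-\sum_{j\in I}\log\big|1-e^{-\tau+i\theta_j(\gamma)}\big|^2=\sum_{j\in I}\sum_{k\ne0}\frac{e^{-|k|\tau}}{|k|}\,e^{ik\theta_j(\gamma)} .$$
This is an absolutely convergent combination of characters of $\Lambda$ with nonnegative coefficients. Since $g$ is positive definite,
$$\sum_{\gamma\in\Lambda} g(\gamma)f(\gamma)\ge0.$$
Moreover, $f(1)=-2|I|\log(1-e^{-2/n})\le n\log n$. Using $e^f\ge1+f$ and (18), we obtain
$$\sum_{\gamma\ne1}g(\gamma)\,e^{f(\gamma)}\ge Z-1-f(1)\ge Z/2.\tag{19}$$

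This is where the exponential loss is avoided: removing the identity costs $1+f(1)$, rather than $e^{f(1)}$.

### Step 5. Integrating over the near planes

Fix $\gamma\ne1$ with $g(\gamma)>0$. Then $[\gamma]\in B-B$, so
$$\ell(\gamma)\le2\sigma\le1/n,\qquad|\theta_j(\gamma)|\le2t/x_j\quad(j\in J).$$
In particular, $\gamma$ occurs in the sum defining $w_\Lambda$. Also $\lambda_\gamma\le3\sigma$ and $\lambda_\gamma^2\le2n^{-2}$. For $z_0=z(\zeta,\rho)$ with $\zeta\in\mathbb G$ and $\rho\in E$, formula (4) gives
$$Q_\gamma(z_0)\le(36+16|J|)\,t^2\le n^{-2}.\tag{20}$$

For $q\in\mathbb C^I$, define a point of the hyperboloid by
$$z_q=\sqrt{1+|q|^2}\;z_0+q .$$
It has the same $s$-coordinate as $z_0$. Its $J_0$-coordinates are those of $z_0$ multiplied by $\sqrt{1+|q|^2}$, and its $I$-coordinates are $q$. By (4) and (20),
$$\begin{aligned}
Q_\gamma(z_q)&=(1+|q|^2)\,Q_\gamma(z_0)+\sum_{j\in I}\big(\lambda_\gamma^2+2-2\cos\theta_j(\gamma)\big)|q_j|^2\\
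&\le Q_\gamma(z_0)+\sum_{j\in I}\big(3n^{-2}+2-2\cos\theta_j(\gamma)\big)|q_j|^2 .
\end{aligned}$$

By (3) and (A2),
$$\tfrac12\big(\varphi(z_q)+\varphi(z_{-q})\big)\ge(1+|q|^2)^{-n^2/2}\varphi(z_0)\ge e^{-n^{-2}|q|^2/t^2}\varphi(z_0),$$
where the last step uses $t\le n^{-2}$. Finally,
$$4n^{-2}+2-2\cos\theta\le2\cosh\tau-2\cos\theta=e^\tau\big|1-e^{-\tau+i\theta}\big|^2 .$$

Symmetrize under $q\mapsto-q$ and evaluate the Gaussian integral in each plane. Since $\tau|I|\le1$, the result is
$$\int_{\mathbb C^I}\varphi(z_q)\,e^{-Q_\gamma(z_q)/t^2}\,dq\ \ge\ e^{-37-16|J|}\,(\pi t^2)^{|I|}\,e^{f(\gamma)}\,\varphi(z_0).\tag{21}$$
This includes the case $I=\varnothing$, where the integral is over a point and $f=0$.

### Step 6. Conclusion

Represent $\bar B$ inside $\{0\le s<\ell_\Lambda\}\subset\mathbb G$. The map $(\zeta,\rho,q)\mapsto z_q$ sends $\bar B\times E\times\mathbb C^I$ injectively into the fundamental domain $\{0\le s<\ell_\Lambda\}$ for $\Lambda$ in $\mathbb H^n$. Its Jacobian is
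$$(1+|q|^2)^{|J|+\delta/2}\prod_{j\in J}\rho_j\ \ge\ 4^{-|J|}\prod_{j\in J}x_j .$$

Integrate (21) using (16), multiply by $g(\gamma)\le1$, and sum over $\gamma\ne1$ using (19). Since $N/2-|I|=|J|+\delta/2$, we find
$$\int_{\Lambda\backslash\mathbb H^n}\varphi\,w_\Lambda\ \ge\ e^{-48}\,(\pi t^2)^{-|J|-\delta/2}\,(4e^{16})^{-|J|}\Big(\prod_{j\in J}x_j\Big)\,|E|\,\frac{VZ}2 .$$

Now use (17), the identity $h=4\pi e^{16}t$, and then (15):
$$\int_{\Lambda\backslash\mathbb H^n}\varphi\,w_\Lambda\ \ge\ \frac{e^{-48}}2\,h^{-|J_0|}\,\sigma|E|\ \ge\ \frac{e^{-48}\kappa L}{2A}\ =\ 2c_1\frac Ln .$$
This is the bound required in Step 1. Proposition 5 follows, completing the proofs of Theorems 1 and 2. ∎
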